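# The explicit formula for the Benjamin–Ono equation at the logarithmic endpoint and the zero dispersion limit for unbounded initial data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Gérard's explicit formula for the Benjamin–Ono equation on the line for all real initial data in $H^{-1/2,\sqrt{\log}}(\mathbb R)$, a space containing every $H^s(\mathbb R)$ with $s>-\frac12$. The proof also gives global well-posedness in this space, and we show that the power of the logarithm cannot be lowered. We then obtain the zero dispersion limit, at all times, for every real datum with $\int|u_0|\log(1+|u_0|)\,dx<\infty$. This covers all of $L^p(\mathbb R)$ for $1<p\le2$. The second result rests on a trace formula for the difference of two solutions.

## 1 Introduction

### 1.1 The Benjamin–Ono equation

The Benjamin–Ono equation [Be, O] is a model for long internal waves in a deep stratified fluid. We study it on the line, for real valued $u$:
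$$\partial_tu=\partial_x(|D|u-u^2),\qquad u(0)=u_0,\qquad D=-i\partial_x. \tag{1.1}$$
A subscript $r$ indicates the real valued elements of a function space. Global well-posedness is due to Saut in $H^2_r$, to Ionescu and Kenig in $L^2_r$, and to Killip, Laurens and Vişan below $L^2_r$.

**Theorem 1.1** ([Sa, IK, KLV1]). *For $u_0\in H^2_r$, equation (1.1) has a unique solution $u(t)=S(t)u_0$ in $C(\mathbb R,H^2_r)$. For $-\frac12<s\le0$, the map $(t,u_0)\mapsto S(t)u_0$ extends to a continuous map $\mathbb R\times H^s_r\to H^s_r$. On $L^2_r$ it preserves the norm.*

The index $s=-\frac12$ is critical for scaling. With $\hat u(\xi)=\int e^{-ix\xi}u\,dx$ and $\gamma\ge0$, let $X^\gamma\subset H^{-1/2}(\mathbb R)$ be the Hilbert space with norm
$$\|u\|_{X^\gamma}^2=\int_{\mathbb R}\frac{\log^{2\gamma}(2+|\xi|)}{1+|\xi|}|\hat u(\xi)|^2d\xi .$$
We will construct the flow, and give a formula for it, on
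$$X:=X^{1/2}=H^{-1/2,\sqrt{\log}}(\mathbb R)\supsetneq\bigcup_{s>-1/2}H^s(\mathbb R).$$

### 1.2 The Lax pair

Let $\Pi=\mathbf 1_{D>0}$, $H^\sigma_+=\Pi H^\sigma$ and $L^2_+=H^0_+$. The bracket $\langle f,g\rangle=\int f\bar g$ also denotes the duality between $H^\sigma$ and $H^{-\sigma}$. Every $f\in H^\sigma_+$ extends holomorphically to the upper half-plane $\mathbb C_+$ by
$$f(z)=\frac1{2\pi}\int_0^\infty e^{iz\xi}\hat f(\xi)\,d\xi=\langle f,e_z\rangle,\qquad \hat e_z(\xi)=e^{-i\bar z\xi}\mathbf 1_{\xi>0}.$$
A real $u\in H^\sigma$ is determined by the values of $\Pi u$ on $\mathbb C_+$. We set
$$T_uf=\Pi(uf),\qquad L_u=D-T_u,\qquad \widehat{Gf}=i\partial_\xi\hat f\ \text{ on }(0,\infty),\qquad I_+f=\hat f(0^+),$$
where the derivative is distributional.

We recall some facts from [G1, G2]. Let $u\in L^2_r\cap L^\infty$, and give $G-2tL_u$ the domain
$$\mathcal E_t=\{f\in L^2_+:\ e^{it\xi^2}\hat f\in H^1(0,\infty)\}.$$
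The space $\mathcal C=\{f\in L^2_+:\hat f\in C_c^\infty([0,\infty))\}$ is a core. For $z\in\mathbb C_+$, the resolvent $R_u(t,z)=(G-2tL_u-z)^{-1}$ exists and has norm at most $1/\operatorname{Im}z$. Moreover,
$$\widehat{R_0(t,z)h}(\xi)=i\int_\xi^\infty e^{it(\eta^2-\xi^2)+iz(\eta-\xi)}\hat h(\eta)\,d\eta,\qquad (G-z)^{-1}h=\frac{h-h(z)}{x-z}. \tag{1.2}$$
Since $R_u=R_0(1-2tT_uR_u)$, the map $h\mapsto\widehat{R_uh}$ is bounded from $L^2_+$ to $C_b([0,\infty))$.

We use the Lax pair through the following statement.

**Proposition 1.2** ([G1, Section 3]; see also [C, proof of Lemma 3.1]). *Let $u_0\in H^2_r$ and $t\in\mathbb R$. There is a unitary operator $W$ on $L^2_+$ such that, for $h\in L^2_+$ and $z\in\mathbb C_+$,*
$$WL_{u_0}W^*=L_{S(t)u_0},\qquad W\Pi u_0=\Pi S(t)u_0,\qquad (Wh)(z)=\frac1{2i\pi}I_+R_{u_0}(t,z)h. \tag{1.3}$$

In the notation of those papers, $W=U(t)e^{itL_{u_0}^2}$.

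### 1.3 The explicit formula

For $u\in X_r$, we will see that $L_u$ is bounded from $H^{1/2}_+$ to $H^{-1/2}_+$. Hence $G-2tL_u$ maps the Hilbert space
$$\mathcal D=\{f\in H^{1/2}_+:\ Gf\in H^{-1/2}_+\}$$
into $H^{-1/2}_+$. Our first result is the following.

**Theorem 1.3.**

*(a) The flow of (1.1) extends uniquely to a continuous map $S:\mathbb R\times X_r\to X_r$, and $S(t+t')=S(t)S(t')$.*

*(b) Let $u_0\in X_r$ and $t\in\mathbb R$. The operator $G-2tL_{u_0}$ with domain $\mathcal D$ is closable in $H^{-1/2}_+$, and $\mathbb C_+$ lies in the resolvent set of its closure. The resolvent is bounded on $H^\sigma_+$ for all $|\sigma|\le\frac12$. Every element of its range has a Fourier transform continuous on $[0,\infty)$.*

*(c) The solution $u(t)=S(t)u_0$ equals $2\operatorname{Re}\Pi u(t)$, where*
$$\Pi u(t,z)=\frac1{2i\pi}I_+\big((G-2tL_{u_0}-z)^{-1}\Pi u_0\big),\qquad z\in\mathbb C_+. \tag{1.4}$$

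The space $X$ is optimal in the scale $X^\gamma$.

**Theorem 1.4.** *There are positive rational functions $u_\delta\in H^2_r$, $0<\delta<1$, with the following two properties as $\delta\to0$.*

1. *For every $0\le\gamma<\frac12$, we have $\|u_\delta\|_{X^\gamma}\to0$ and $\int u_\delta\log^{2\gamma}(2+u_\delta)\,dx\to0$.*
2. *For every $t\neq0$, there is $z\in\mathbb C_+$ with $\liminf|(\Pi S(t)u_\delta)(z)|>0$.*

*Thus, for $t\ne0$ and $\gamma<\frac12$, the map $S(t)$ has no continuous extension from $X^\gamma_r$ to any Sobolev space. This includes $X^0_r=H_r^{-1/2}(\mathbb R)$.*

**Remark 1.5.** Formula (1.4) was found by Gérard [G1] for $u_0\in L^2_r\cap L^\infty$. Chen [C] extended it to $L^2_r$, and asked whether the resolvent exists and the formula holds in $H^s$ for $-\frac12<s<0$. In that range, Pan and Tian [PT, Theorem 1.3] express $\Pi u(t,z)$ as the limit of the right-hand sides of (1.4) along Schwartz approximations of $u_0$. Theorem 1.3 constructs the resolvent for the rough datum itself, and it goes beyond the well-posedness range of [KLV1].

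On the torus, well-posedness in $H^{-1/2,\sqrt{\log}}$ is due to Gérard and Topalov [GT], who use Birkhoff coordinates. Ill-posedness in $H^{-1/2}(\mathbb T)$ is due to Gérard, Kappeler and Topalov [GKT], and our $u_\delta$ are modelled on their example. We are not aware of earlier versions of these two results on the line.

### 1.4 Zero dispersion limit

For $\varepsilon>0$ and $u_0\in X_r$, the solution of
$$\partial_tu^\varepsilon=\partial_x\big(\varepsilon|D|u^\varepsilon-(u^\varepsilon)^2\big),\qquad u^\varepsilon(0)=u_0, \tag{1.5}$$
is $u^\varepsilon(t)=\varepsilon S(\varepsilon t)(u_0/\varepsilon)$. After work on special data, in particular by Miller and Xu [MX], Gérard [G2] identified its weak limit for $u_0\in L^2_r\cap L^\infty$. We will use this result in the following form.

**Theorem 1.6** ([G2]; see also [C]). *Let $u_0\in L^2_r\cap L^\infty$ and $t\neq0$. Then $u^\varepsilon(t)$ converges weakly in $L^2$ as $\varepsilon\to0$, and*
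$$\lim_{\varepsilon\to0}\Pi u^\varepsilon(t,z)=\frac1{4i\pi t}\int_{\mathbb R}\operatorname{Log}\Big(1+\frac{2tu_0(y)}{y-z}\Big)dy,\qquad z\in\mathbb C_+, \tag{1.6}$$
*where $\operatorname{Log}$ is the principal branch.*

Chen [C] extended this to locally bounded $u_0\in L^2_r$ with $u_0(x)=o(|x|)$, and for short times to $u_0\in L^2_r$ with $|u_0(x)|\le C\langle x\rangle$. The case of general $L^2_r$ data was left open there, even for short times. We refer to [GH] for the Benjamin–Ono hierarchy and to [GGM] for a recent survey.

Our second result covers all of $L^2_r$, as well as data of infinite $L^2$ norm. Put $k(s,v)=\mathbf 1_{0<s<v}-\mathbf 1_{v<s<0}$.

**Theorem 1.7.** *Let $u_0$ be a real measurable function with*
$$\int_{\mathbb R}|u_0|\log(1+|u_0|)\,dx<\infty. \tag{1.7}$$
*Then $u_0\in X_r$. For every $t\ne0$, as $\varepsilon\to0$, the solution $u^\varepsilon(t)$ converges in $\mathcal S'(\mathbb R)$ to the function*
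$$ZD[u_0](t,x)=\int_{\mathbb R}k\big(s,u_0(x-2ts)\big)\,ds, \tag{1.8}$$
*which belongs to $L^1+L^2$, and (1.6) holds. If $u_0\in L^2_r$, the convergence holds weakly in $L^2$.*

**Remark 1.8.** Condition (1.7) holds on $L^p_r$ for $1<p\le2$. Expression (1.8) is Brenier's transport-collapse operator [Br], whose role in this problem was pointed out in [G2].

To compare two solutions uniformly in $\varepsilon$, we prove the following identity. It is in the spirit of the determinant formulas for multisolitons [Mat] and for rational data [BGGM].

**Lemma 1.9** (Trace formula). *Let $v,w\in L^2_r\cap L^\infty$ with $v-w\in L^1$. For $t\ne0$ and $z\in\mathbb C_+$, the operator $R_v(t,z)-R_w(t,z)$ is trace class on $L^2_+$, and*
$$(\Pi S(t)v)(z)-(\Pi S(t)w)(z)=-i\operatorname{Tr}\big(R_v(t,z)-R_w(t,z)\big). \tag{1.9}$$

### 1.5 Trace ideals and finite rank perturbations

We write $\|\cdot\|_{\mathfrak S_1}$, $\|\cdot\|_{\mathfrak S_2}$ and $\|\cdot\|_{\mathfrak S_\infty}=\|\cdot\|$ for the trace, Hilbert–Schmidt and operator norms.

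**Definition 1.10.** For $p\in\{1,2,\infty\}$, the class $\mathcal O_p(r,N)$ consists of the bounded operators $A=A_0+F$ with $\|A_0\|_{\mathfrak S_p}\le r$ and $\operatorname{rank}F\le N$.

These classes are stable under adjoints. For $\frac1p+\frac1{p'}=\frac1q$, they satisfy
$$\mathcal O_p(r,N)+\mathcal O_p(r',N')\subset\mathcal O_p(r+r',N+N'),\qquad \mathcal O_p(r,N)\,\mathcal O_{p'}(r',N')\subset\mathcal O_q(rr',N+N').$$
If $P$ is the orthogonal projection onto $(\ker F)^\perp$, then $A=A_0(1-P)+AP$. Therefore
$$A\in\mathcal O_1(r,N)\quad\Longrightarrow\quad\|A\|_{\mathfrak S_1}\le r+N\|A\|. \tag{1.10}$$

### 1.6 Structure of the paper

In Section 2 we construct the resolvent, and show that the right-hand side of (1.4) is weakly continuous on certain invariant convex sets. A uniformly convex conserved quantity then gives strong continuity, which proves Theorem 1.3. The section ends with the proof of Theorem 1.4. Explicit formulas have been used to extend other integrable flows in [GP, KLV2].

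In Section 3 we prove Lemma 1.9 and Theorem 1.7. Section 4 lists some remaining questions, and the appendix contains two estimates related to (1.7).

## 2 Proof of the explicit formula at the endpoint

We begin with the a priori bounds. For $\kappa\ge1$, the expression
$$\|u\|_\kappa^2=\frac1{4\pi^2}\int_{\mathbb R}\frac{\log(1+|\xi|/\kappa)}{|\xi|}|\hat u(\xi)|^2d\xi$$
defines an equivalent norm on $X$. For fixed $u$, it decreases to $0$ as $\kappa\to\infty$. For $u\in X_r$ and $f\in H^{1/2}_+$, we define $T_uf$ by the absolutely convergent integral
$$\widehat{T_uf}(\xi)=\frac1{2\pi}\int_0^\infty\hat u(\xi-\eta)\hat f(\eta)\,d\eta,\qquad\xi\ge0. \tag{2.1}$$
On $L^2_+$, set $Q_\kappa=(D+\kappa)^{-1/2}$ and $K_\kappa(u)=Q_\kappa T_uQ_\kappa$. The identity $\int_\kappa^\infty\frac{d\mu}{\mu(\mu+\xi)}=\xi^{-1}\log(1+\xi/\kappa)$ gives
$$\|K_\kappa(u)\|_{\mathfrak S_2}^2=\|u\|_\kappa^2=\frac1\pi\int_\kappa^\infty\|Q_\mu\Pi u\|_{L^2}^2\frac{d\mu}\mu. \tag{2.2}$$
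Thus $L_u:H^{1/2}_+\to H^{-1/2}_+$ is bounded and symmetric. As quadratic forms,
$$\tfrac9{10}(D+\kappa)\le L_u+\kappa\le\tfrac{11}{10}(D+\kappa)\qquad\text{if }\|u\|_\kappa\le\tfrac1{10}. \tag{2.3}$$
For $\|u\|_\kappa<1$, define
$$\alpha_\kappa(u)=\frac1\pi\int_\kappa^\infty\big\langle(L_u+\mu)^{-1}\Pi u,\Pi u\big\rangle\frac{d\mu}\mu,$$
and let
$$\mathcal B_\kappa=\big\{u\in X_r:\ \|u\|_\kappa\le\tfrac1{10},\ \alpha_\kappa(u)\le\tfrac1{200}\big\}.$$
The Hilbert–Schmidt identity and the conserved quantity $\alpha_\kappa$ go back to Talbut [T] and to [KLV1]. We will also use the convexity of $\alpha_\kappa$.

**Lemma 2.1.**

*(i) The set $\mathcal B_\kappa$ is convex and weakly sequentially compact. It contains the ball $\|u\|_\kappa\le\frac1{20}$, and $H^2_r\cap\mathcal B_\kappa$ is dense in it.*

*(ii) If $u_n\in\mathcal B_\kappa$ and $u_n\rightharpoonup u$ in $X$, then $\alpha_\kappa(u)\le\liminf\alpha_\kappa(u_n)$. If also $\alpha_\kappa(u_n)\to\alpha_\kappa(u)$, then $u_n\to u$ in $X$.*

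*(iii) If $u\in H^2_r\cap\mathcal B_\kappa$, then $S(t)u\in\mathcal B_\kappa$ and $\alpha_\kappa(S(t)u)=\alpha_\kappa(u)$ for all $t$.*

*Proof.* Expanding $(L_u+\mu)^{-1}=Q_\mu(1-K_\mu(u))^{-1}Q_\mu$, we get $\alpha_\kappa(u)=\|u\|_\kappa^2+\sum_{\ell\ge3}a_\ell(u,\dots,u)$, where
$$a_\ell(u_1,\dots,u_\ell)=\frac1\pi\operatorname{Re}\int_\kappa^\infty\big\langle K_\mu(u_2)\cdots K_\mu(u_{\ell-1})Q_\mu\Pi u_1,Q_\mu\Pi u_\ell\big\rangle\frac{d\mu}\mu .$$
By (2.2) and Cauchy–Schwarz, $|a_\ell(u_1,\dots,u_\ell)|\le\prod_j\|u_j\|_\kappa$. On the ball $\|u\|_\kappa\le\frac1{10}$, this yields
$$\tfrac89\|u\|_\kappa^2\le\alpha_\kappa(u)\le\tfrac{10}9\|u\|_\kappa^2 \tag{2.4}$$
and
$$d^2\alpha_\kappa(u)(v,v)\ge\Big(2-\sum_{\ell\ge3}\ell(\ell-1)10^{2-\ell}\Big)\|v\|_\kappa^2\ge\|v\|^2_\kappa .$$
Hence, for $u,v$ in that ball,
$$\alpha_\kappa(v)\ge\alpha_\kappa(u)+d\alpha_\kappa(u)(v-u)+\tfrac12\|v-u\|_\kappa^2. \tag{2.5}$$
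So $\mathcal B_\kappa$ is closed, bounded and convex, and by (2.4) it contains the ball of radius $\frac1{20}$. It is therefore the closure of its interior, which proves (i). Assertion (ii) follows from (2.5) with $v=u_n$.

For (iii), consider the closed set of times at which $\|S(t)u\|_\kappa\le\frac1{10}$. At such a time, (1.3) gives $\alpha_\kappa(S(t)u)=\alpha_\kappa(u)$. Then (2.4) gives $\|S(t)u\|_\kappa^2\le\frac9{1600}<\frac1{100}$. The set is thus also open, and it equals $\mathbb R$. ∎

Next we study the space $\mathcal D$. If $f,g\in\mathcal D$, then $\hat f,\hat g\in H^1(0,N)$ for all $N$, and $\hat f\,\overline{\hat g}\in W^{1,1}(0,\infty)$. For $u\in X_r$, integration by parts gives
$$\big\langle(G-2tL_u-z)f,g\big\rangle-\big\langle f,(G-2tL_u-\bar z)g\big\rangle=\frac1{2i\pi}I_+f\,\overline{I_+g}. \tag{2.6}$$
In particular,
$$\operatorname{Im}\big\langle(G-2tL_u)f,f\big\rangle=-\frac1{4\pi}|I_+f|^2. \tag{2.7}$$
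The logarithm in the definition of $X$ provides the following compactness.

**Lemma 2.2.** *If $u_n\rightharpoonup u$ in $X_r$ and $f_n\rightharpoonup f$ in $\mathcal D$, then $\langle\Pi u_n,f_n\rangle\to\langle\Pi u,f\rangle$ and $T_{u_n}f_n\rightharpoonup T_uf$ in $H^{-1/2}_+$.*

*Proof.* By Rellich's theorem, $\hat f_n\to\hat f$ uniformly on each interval $[0,N]$. The $H^{1/2}$ bound gives
$$\int_N^\infty\frac{1+\eta}{\log(2+\eta)}|\hat f_n-\hat f|^2d\eta\le\frac C{\log(2+N)} .$$
So $\hat f_n\to\hat f$ strongly in $L^2\big(\frac{1+\eta}{\log(2+\eta)}d\eta\big)$, and the first claim follows.

In the dual weighted space, $\hat u_n(\xi-\cdot)$ converges weakly to $\hat u(\xi-\cdot)$, with bounds locally uniform in $\xi$. By (2.1), $\widehat{T_{u_n}f_n}\to\widehat{T_uf}$ pointwise and locally boundedly. Since $T_{u_n}f_n$ is bounded in $H^{-1/2}_+$, the second claim follows. ∎

We can now solve the resolvent equation and its adjoint.

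**Lemma 2.3.** *Let $u\in\mathcal B_\kappa$, $t\in\mathbb R$, $z\in\mathbb C_+$ and $y=\operatorname{Im}z$.*

*(i) There is a unique $\psi=\psi_u(t,z)\in\mathcal D$ with*
$$(G-2tL_u-\bar z)\psi=0,\qquad I_+\psi=1. \tag{2.8}$$
*Its norm in $\mathcal D$ is bounded uniformly for $u\in\mathcal B_\kappa$ and $(t,z)$ in a compact set.*

*(ii) For $h\in H^{1/2}_+$, there is a unique $f\in\mathcal D$ with $(G-2tL_u-z)f=h$. It satisfies*
$$\|f\|_{H^\sigma}\le C_\kappa(y^{-1}+y^{-3/2})\|h\|_{H^\sigma},\qquad|\sigma|\le\tfrac12. \tag{2.9}$$

*Proof.* Both uniqueness statements follow from (2.7), applied to the difference of two solutions.

For existence, suppose first that $u\in H^2_r\cap\mathcal B_\kappa$, and take $W$ from Proposition 1.2. By Lemma 2.1(iii), inequality (2.3) holds for both $u$ and $S(t)u$. Hence $W$ and $W^*$ are bounded on $H^{1/2}_+$ by a constant depending only on $\kappa$. By duality and interpolation, the same is true on $H^\sigma_+$ for $|\sigma|\le\frac12$.

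Set $\psi=W^*e_z\in H^{1/2}_+$. For $g\in\mathcal C$, the last identity in (1.3) gives
$$\big\langle(G-2tL_u-z)g,\psi\big\rangle=\frac1{2i\pi}I_+g.$$
Taking $\hat g$ supported in $(0,\infty)$, we find $G\psi=(2tL_u+\bar z)\psi$. So $\psi\in\mathcal D$, with the stated bound. Comparison with (2.6) then gives $I_+\psi=1$.

Next, (1.3) and the resolvent identity give
$$(WR_u(t,z)h)(\zeta)=\frac{(Wh)(\zeta)-(Wh)(z)}{\zeta-z},$$
that is, $R_u(t,z)=W^*(G-z)^{-1}W$. Let $\tau_\eta$ be the shift defined by $\widehat{\tau_\eta h}(\xi)=\hat h(\xi+\eta)$ for $\xi>0$. Its norm on $H^\sigma_+$ is at most $C(1+\eta)^{1/2}$, and $(G-z)^{-1}=i\int_0^\infty e^{iz\eta}\tau_\eta\,d\eta$ by (1.2). Thus $f=R_u(t,z)h$ satisfies (2.9). The equation then bounds $f$ in $\mathcal D$, uniformly in $u$.

For general $u\in\mathcal B_\kappa$, take $u_n\in H^2_r\cap\mathcal B_\kappa$ converging to $u$ in $X$. The corresponding $\psi_n$ and $f_n$ are bounded in $\mathcal D$. By Lemma 2.2, their weak limit points solve the limiting problems, and the bounds pass to the limit. ∎

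By (2.9), the map $h\mapsto f$ extends to a bounded operator on $H^{-1/2}_+$, which we again call $R_u(t,z)$. It is bounded on each $H^\sigma_+$ with $|\sigma|\le\frac12$. If $u\in L^2_r\cap L^\infty$, it agrees on $L^2_+$ with the operator of Section 1.2, because the solution in (ii) then lies in $\mathcal E_t$.

**Corollary 2.4.** *Let $u\in X_r$. Then $R_u(t,z)$ is the resolvent of the closure of $G-2tL_u$ in $H^{-1/2}_+$. For $h\in H^{-1/2}_+$, the function $\widehat{R_u(t,z)h}$ is continuous on $[0,\infty)$, and*
$$\frac1{2i\pi}I_+R_u(t,z)h=\langle h,\psi_u(t,z)\rangle. \tag{2.10}$$

*Proof.* Choose $\kappa$ with $u\in\mathcal B_\kappa$, and write $A=G-2tL_u$ and $R(z)=R_u(t,z)$. With $u_n$ as in the previous proof, uniqueness and (2.9) show that $R_{u_n}(t,z)\to R(z)$ in the weak operator topology of $H^{-1/2}_+$. For $g\in\mathcal C$, we also have $L_{u_n}g\to L_ug$ strongly in $H^{-1/2}_+$. Hence $R(z)(A-z)g=g$ on $\mathcal C$, and by density on $\mathcal D$.

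It follows from (2.9) that $-i\mu R(i\mu)g=g-R(i\mu)Ag\to g$ as $\mu\to+\infty$. By density, $-i\mu R(i\mu)\to1$ strongly on $H_+^{-1/2}$. Uniqueness in Lemma 2.3 gives the resolvent identity, so $\ker R(z)$ does not depend on $z$ and is therefore trivial. Thus $R(z)$ is the resolvent of a closed extension of $A$. This extension is the closure of $A$, because $(A-z)\mathcal D\supset H^{1/2}_+$ is dense.

Now let $h\in H^{1/2}_+$ and $f=R(z)h$. For $\eta\ge0$, put $f_\eta=\mathbf 1_{[0,\eta]}(D)f$. By (2.1), $\tau_\eta T_uf=T_u\tau_\eta f+\tau_\eta T_uf_\eta$. Therefore
$$(A-z-2t\eta)\tau_\eta f=\tau_\eta(h-2tT_uf_\eta),$$
and (2.6) yields
$$\hat f(\eta)=2i\pi\big\langle\tau_\eta(h-2tT_uf_\eta),\psi_u(t,z+2t\eta)\big\rangle.$$
At $\eta=0$, this is (2.10). For $\eta\le N$ we have $\|f_\eta\|_{H^{1/2}}\le C_N\|f\|_{H^{-1/2}}$, so Lemma 2.3 gives $\sup_{[0,N]}|\hat f|\le C\|h\|_{H^{-1/2}}$. Continuity and (2.10) therefore extend to all $h\in H^{-1/2}_+$ by density. ∎

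*Proof of Theorem 1.3.* Part (b) is contained in Corollary 2.4 and (2.9). By (2.10), the right-hand side of (1.4) equals
$$F(t,u_0,z):=\langle\Pi u_0,\psi_{u_0}(t,z)\rangle.$$

*Step 1: weak continuity of $F$.* Let $t_n\to t$, and let $u_n\in\mathcal B_\kappa$ converge weakly to $u_0$. The sequence $\psi_{u_n}(t_n,z)$ is bounded in $\mathcal D$. By Lemma 2.2, each of its weak limit points solves (2.8), and so equals $\psi_{u_0}(t,z)$. Applying Lemma 2.2 once more, we get
$$F(t_n,u_n,z)\to F(t,u_0,z). \tag{2.11}$$

*Step 2: construction of the flow.* Given $u_0\in\mathcal B_\kappa$, choose $u_n\in H^2_r\cap\mathcal B_\kappa$ converging strongly to $u_0$. Then $S(t)u_n\in\mathcal B_\kappa$, and $(\Pi S(t)u_n)(z)=F(t,u_n,z)$ by (1.3). By (2.11), the sequence $S(t)u_n$ has exactly one weak limit point, which we call $S(t)u_0$.

This limit lies in $\mathcal B_\kappa$ and satisfies (1.4), so it depends neither on the sequence nor on $\kappa$. Since the sets $\mathcal B_\kappa$ cover $X_r$, this defines $S$ on $\mathbb R\times X_r$. By (2.11), the map $S:\mathbb R\times\mathcal B_\kappa\to\mathcal B_\kappa$ is weakly sequentially continuous. In particular, the group law passes to the limit.

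*Step 3: strong continuity.* Lemma 2.1 gives
$$\alpha_\kappa(S(t)u_0)\le\liminf\alpha_\kappa(S(t)u_n)=\lim\alpha_\kappa(u_n)=\alpha_\kappa(u_0).$$
The same inequality, applied to the datum $S(t)u_0$ and the time $-t$, gives the reverse bound. So $\alpha_\kappa$ is conserved on $\mathcal B_\kappa$.

Finally, let $(t_n,v_n)\to(t,v)$ in $\mathbb R\times X_r$, and choose $\kappa$ with $\|v\|_\kappa<\frac1{20}$. Then $v_n\in\mathcal B_\kappa$ for large $n$, so $S(t_n)v_n\rightharpoonup S(t)v$. Moreover,
$$\alpha_\kappa(S(t_n)v_n)=\alpha_\kappa(v_n)\to\alpha_\kappa(v)=\alpha_\kappa(S(t)v).$$
By Lemma 2.1(ii), the convergence is strong. The extension is unique because $H^2_r$ is dense in $X_r$. ∎

Since $H^s$ embeds continuously in $X$ for $s>-\frac12$, this flow agrees with that of Theorem 1.1.

We turn to optimality. The idea is to choose small data for which $L_u$ keeps an eigenvalue at $-1$.

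*Proof of Theorem 1.4.* Let $1/c_\delta$ be the largest eigenvalue of the Hilbert–Schmidt operator on $L^2(0,\infty)$ with kernel
$$(1+\xi)^{-1/2}e^{-\delta|\xi-\eta|}(1+\eta)^{-1/2}.$$
Put $\ell=\log(1+1/\delta)$. Testing on $(1+\xi)^{-1/2}\mathbf 1_{\xi<1/\delta}$ gives $0<c_\delta\le e/\ell$. We set
$$u_\delta(x)=\frac{2c_\delta\,\delta}{x^2+\delta^2},\qquad\hat u_\delta(\xi)=2\pi c_\delta e^{-\delta|\xi|}.$$
Both $\|u_\delta\|_{X^\gamma}^2$ and $\int u_\delta\log^{2\gamma}(2+u_\delta)$ are $O(\ell^{2\gamma-1})$. This proves the first property.

The kernel is positive, so its largest eigenvalue has a nonnegative eigenfunction. We thus obtain $\phi_\delta\in H^{1/2}_+\setminus\{0\}$ with $\hat\phi_\delta\ge0$ and $L_{u_\delta}\phi_\delta=-\phi_\delta$. The function $g=(1+\xi)\hat\phi_\delta$ satisfies
$$g(\xi)=c_\delta\int_0^\infty e^{-\delta|\xi-\eta|}\frac{g(\eta)}{1+\eta}d\eta.$$
It is therefore positive and bounded, and $|g'|\le\delta g$. Normalize $g(0)=1$, so that $e^{-\delta\xi}\le g(\xi)\le e^{\delta\xi}$. Splitting the integral at $\eta=1/\delta$ gives
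$$\|g\|_{L^\infty}\le e^2+2c_\delta\|g\|_{L^\infty}.$$
So $g$ is uniformly bounded for small $\delta$. By dominated convergence,
$$\hat\phi_\delta\to\hat\phi_0:=(1+\xi)^{-1}\quad\text{in }H^1(0,\infty). \tag{2.12}$$

Fix $t\ne0$, and choose $z\in\mathbb C_+$ with $\int_0^\infty e^{it\xi^2+iz\xi}d\xi\ne0$; any $z=i\mu$ with $\mu$ large will do. Let $\psi^\delta=\psi_{u_\delta}(t,z)$. By (2.7), $\|\psi^\delta\|_{L^2}^2=1/(4\pi\operatorname{Im}z)$. By (2.1), (2.10) and (1.4), the function $b_\delta=\widehat{T_{u_\delta}\psi^\delta}$ satisfies
$$b_\delta(0)=\overline{(\Pi S(t)u_\delta)(z)},\qquad\|b_\delta'\|_{L^\infty}\le c_\delta\sqrt\delta\,\|\hat\psi^\delta\|_{L^2}\to0.$$

Suppose that $b_\delta(0)\to0$ along a sequence $\delta\to0$. Then $b_\delta\to0$ locally uniformly. Equation (2.8) reads
$$i\partial_\xi\hat\psi^\delta=(2t\xi+\bar z)\hat\psi^\delta-2tb_\delta,\qquad\hat\psi^\delta(0)=1.$$
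Hence $\hat\psi^\delta\to\hat\psi^0:=e^{-it\xi^2-i\bar z\xi}$ locally uniformly, and so weakly in $L^2(0,\infty)$.

By (2.6), $\langle(G+2t-z)\phi_\delta,\psi^\delta\rangle=\frac1{2i\pi}$. Using (2.12), we obtain $\langle(G+2t-z)\phi_0,\psi^0\rangle=\frac1{2i\pi}$. On the other hand, integration by parts gives
$$\big\langle(G+2t-z)\phi_0,\psi^0\big\rangle=\frac1{2i\pi}+2t\big\langle\phi_0,(D+1)\psi^0\big\rangle=\frac1{2i\pi}+\frac t\pi\int_0^\infty e^{it\xi^2+iz\xi}d\xi .$$
This contradicts the choice of $z$, and proves the second property. The last assertion follows because $u\mapsto\Pi u(z)$ is continuous on every Sobolev space. ∎

## 3 Proof of the formula for the zero dispersion limit

In this section $t\ne0$ is fixed and $0<\varepsilon\le1$. Constants $C$ depend only on $t$, and constants $C_\eta$ only on $t$ and $\eta$.

We first pass to self-adjoint operators on the whole space $L^2(\mathbb R)$. Let
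$$J=x-2\varepsilon tD=e^{-i\varepsilon tD^2}x\,e^{i\varepsilon tD^2}.$$
For $a\in\mathbb R$, we also have
$$J-a=E_a(-2\varepsilon tD)E_a^*,\qquad E_a=e^{i(x-a)^2/(4\varepsilon t)}. \tag{3.1}$$
For $v\in L^2_r\cap L^\infty$ and $z\notin\mathbb R$, put
$$\mathcal R_v(z)=(J+2t\Pi v\Pi-z)^{-1}.$$
The projection $\Pi$ maps $\operatorname{Dom}J$ into $\mathcal E_{\varepsilon t}$, and $\Pi J=(G-2\varepsilon tD)\Pi$ on $\operatorname{Dom}J$. Consequently
$$R_{v/\varepsilon}(\varepsilon t,z)\,\Pi=\Pi\,\mathcal R_v(z),\qquad z\in\mathbb C_+. \tag{3.2}$$
With $Z=|2t(v-w)|^{1/2}\Pi$, the resolvent identity takes the form
$$\mathcal R_v(z)-\mathcal R_w(z)=-\big(Z\mathcal R_v(\bar z)\big)^*\operatorname{sgn}\big(t(v-w)\big)\,Z\mathcal R_w(z). \tag{3.3}$$

**Lemma 3.1.** *Let $0\le V\in L^1\cap L^\infty$, $a\in\mathbb R$, $\kappa\ge1$ and $\Lambda=(\kappa+|J-a|)^{-1/2}$. Then*
$$\|V^{1/2}\Pi\Lambda^2\|_{\mathfrak S_2}^2\le\frac C{\varepsilon\kappa}\int V, \tag{3.4}$$
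*and, for $0<\eta\le1$,*
$$V^{1/2}\Pi\Lambda\in\mathcal O_\infty\Big(\eta,\ \frac{C_\eta}\varepsilon\int V\log(2+V)\Big). \tag{3.5}$$

*Proof.* Write $\Pi=\chi(D)+\theta(D)$, where $\chi(\xi)=\min(\max(\xi,0),1)$, so that $|\theta|\le\mathbf 1_{[0,1]}$. Since $[J,\chi(D)]=i\chi'(D)$ has norm one, we have $\|\Lambda^{-2}\chi(D)\Lambda^2\|\le3$. By interpolation, $\|\Lambda^{-1}\chi(D)\Lambda\|\le3$. For $j=1,2$, we decompose
$$V^{1/2}\Pi\Lambda^j=V^{1/2}\Lambda^j\big(\Lambda^{-j}\chi(D)\Lambda^j\big)+V^{1/2}\theta(D)\Lambda^j.$$
The squared Hilbert–Schmidt norm of the last term is at most $(2\pi\kappa^j)^{-1}\int V$. In particular, this term belongs to $\mathcal O_\infty(\eta/2,\eta^{-2}\int V)$.

Put $b=2\varepsilon|t|$. By (3.1), $V^{1/2}\Lambda^j$ is unitarily equivalent to $V^{1/2}(\kappa+b|D|)^{-j/2}$. For $j=2$, its squared Hilbert–Schmidt norm is $(\pi b\kappa)^{-1}\int V$, which gives (3.4). For $j=1$, Lemma A.2 applied to $36\eta^{-2}V$ gives
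$$V^{1/2}\Lambda\in\mathcal O_\infty\Big(\frac\eta6,\ \frac{C_\eta}\varepsilon\int V\log(2+V)\Big),$$
and (3.5) follows. ∎

We now prove the trace formula. It comes from the rank one commutator of $G$ with a Toeplitz operator, which also underlies [G1].

*Proof of Lemma 1.9.* Take $\varepsilon=1$, and write $R_v=R_v(t,z)$ and $\Delta(z)=R_v-R_w$. We have
$$\mathcal R_v=\mathcal R_0(1-2t\Pi v\Pi\,\mathcal R_v), \tag{3.6}$$
and likewise for $w$. By (3.4), $Z\mathcal R_v(z)$ and $Z\mathcal R_w(z)$ are therefore Hilbert–Schmidt for all nonreal $z$, with norms tending to $0$ as $|\operatorname{Im}z|\to\infty$. By (3.2), (3.3) and the resolvent identity, $\Delta$ is holomorphic with values in $\mathfrak S_1$, and $\|\Delta(z)\|_{\mathfrak S_1}\to0$ as $\operatorname{Im}z\to\infty$. The left-hand side of (1.9) also tends to $0$. So it suffices to show that the two sides have the same derivative in $z$.

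Let $\Gamma=(G-i\mu)^{-1}$, with $\mu>0$. By (1.2), $\Gamma$ preserves $\mathcal C$, and on $\mathcal C$ we have $[G,\Gamma]=0$ and $[D,\Gamma]=i\Gamma^2$. Since $\Gamma\Pi g=\Pi\big(g/(x-i\mu)\big)$ for $g\in L^2$, we also have
$$[T_v,\Gamma]f=-f(i\mu)\,\Gamma\Pi v.$$
As $\mathcal C$ is a core, $\Gamma$ preserves $\mathcal E_t$, and $[\Gamma,R_v]=R_v[G-2tL_v,\Gamma]R_v$. Explicitly,
$$[\Gamma,R_v]h=-2it\,R_v\Gamma^2R_vh-2t\,(R_vh)(i\mu)\,R_v\Gamma\Pi v.$$
Subtract the same identity for $w$ and take traces. We have $\operatorname{Tr}[\Gamma,\Delta]=0$. Since $\Delta'=R_v^2-R_w^2$, we also have
$$\operatorname{Tr}(R_v\Gamma^2R_v-R_w\Gamma^2R_w)=\operatorname{Tr}(\Delta\Gamma^2R_v+R_w\Gamma^2\Delta)=\operatorname{Tr}(\Gamma^2\Delta').$$
Hence
$$-i\operatorname{Tr}(\Gamma^2\Delta')=\big(R_v^2\Gamma\Pi v-R_w^2\Gamma\Pi w\big)(i\mu).$$

Multiply by $(-i\mu)^2$ and let $\mu\to\infty$. The contractions $-i\mu\Gamma$ converge strongly to the identity, and
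$$-i\mu f(i\mu)=\frac1{2i\pi}\int_0^\infty\mu e^{-\mu\xi}\hat f(\xi)\,d\xi .$$
Recall that $h\mapsto\widehat{R_vh}$ and $h\mapsto\widehat{R_wh}$ are bounded from $L^2_+$ to $C_b([0,\infty))$. We obtain
$$-i\operatorname{Tr}\Delta'(z)=\frac1{2i\pi}I_+\big(R_v^2\Pi v-R_w^2\Pi w\big).$$
By (1.4), this is the derivative of the left-hand side of (1.9). ∎

Let $v^\varepsilon,w^\varepsilon$ be the solutions of (1.5) with data $v,w$ as in Lemma 1.9. Rescaling (1.9) and using (3.2), we get
$$|\Pi v^\varepsilon(t,z)-\Pi w^\varepsilon(t,z)|\le\varepsilon\,\|\mathcal R_v(z)-\mathcal R_w(z)\|_{\mathfrak S_1}. \tag{3.7}$$
By (1.10), errors of rank much smaller than $1/\varepsilon$ are negligible here. We exploit this as in the classical extension of Weyl asymptotics to singular potentials.

**Lemma 3.2.** *Let $u_0$ satisfy (1.7), and let $v_M=u_0\mathbf 1_{|u_0|\le M}$ for $M\ge1$. There are numbers $d_M$, tending to $0$ as $M\to\infty$, such that*
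$$|\Pi u^\varepsilon(t,z)-\Pi v_M^\varepsilon(t,z)|\le d_M\big(1+(\operatorname{Im}z)^{-2}\big)$$
*for all $0<\varepsilon\le1$ and $z\in\mathbb C_+$.*

*Proof.* By (1.7), $v_M\in L^2_r\cap L^\infty$ and
$$\omega(M):=\int_{|u_0|>M}|u_0|\log(1+|u_0|)\,dx\to0 .$$
Fix $1\le m\le M\le M'$, $0<\eta\le1$ and $z=a+iy\in\mathbb C_+$. Let $\kappa=1+16|t|m$, let $\zeta=a\pm i\kappa$, and take $\Lambda$ as in Lemma 3.1. For $v\in\{v_M,v_{M'}\}$, put
$$Y=|2t(v-v_m)|^{1/2}\Pi,\qquad Z=|2t(v_{M'}-v_M)|^{1/2}\Pi,\qquad\mathfrak s=\operatorname{sgn}(tu_0).$$
Then $\mathcal V:=2t\Pi v\Pi=2t\Pi v_m\Pi+Y^*\mathfrak sY$. By (3.5),
$$Y\Lambda\in\mathcal O_\infty(\tfrac13,N_1),\qquad Z\Lambda\in\mathcal O_\infty(\eta,N_2),\qquad N_1=\frac{C\omega(m)}\varepsilon,\quad N_2=\frac{C_\eta\omega(M)}\varepsilon. \tag{3.8}$$

*Step 1: factorization of $\mathcal R_v(\zeta)$.* The bounded operator $\Omega=(J-\zeta)\Lambda^2$ satisfies $\|\Omega^{-1}\|\le\sqrt2$ and $\Lambda\Omega^{-1}\Lambda=\mathcal R_0(\zeta)$. Set $B=\Omega+\Lambda\mathcal V\Lambda$. The resolvent identity shows that $B$ is invertible, with
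$$B^{-1}=\Omega^{-1}-\Omega^{-1}\Lambda\big(\mathcal V-\mathcal V\mathcal R_v(\zeta)\mathcal V\big)\Lambda\Omega^{-1},\qquad\mathcal R_v(\zeta)=\Lambda B^{-1}\Lambda.$$
Since $2|t|m/\kappa\le\frac18$, (3.8) gives $B-\Omega\in\mathcal O_\infty(\frac18+\frac19,2N_1)$. Thus there is an operator $B_0$ with $\|B_0-\Omega\|\le\frac14$ and $\operatorname{rank}(B-B_0)\le2N_1$. We have $\|B_0^{-1}\|\le3$ and $B^{-1}-B_0^{-1}=B^{-1}(B_0-B)B_0^{-1}$. Therefore
$$B^{-1}\in\mathcal O_\infty(3,2N_1). \tag{3.9}$$

*Step 2: a Hilbert–Schmidt bound up to finite rank.* By (3.4) and (3.6),
$$\|Z\mathcal R_{v_m}(\zeta)\|_{\mathfrak S_2}^2\le\frac{C\omega(M)}\varepsilon,\qquad\|Y\mathcal R_{v_m}(\zeta)\|_{\mathfrak S_2}^2\le\frac{C\omega(m)}\varepsilon.$$
The resolvent identity and Step 1 give
$$Z\mathcal R_v(\zeta)=Z\mathcal R_{v_m}(\zeta)-(Z\Lambda)B^{-1}(Y\Lambda)^*\,\mathfrak s\,Y\mathcal R_{v_m}(\zeta).$$
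Put $r=\omega(M)+\eta^2\omega(m)$. By (3.8) and (3.9), this operator belongs to $\mathcal O_2(C\sqrt{r/\varepsilon},\,3N_1+N_2)$. Moreover,
$$\mathcal R_v(a\pm iy)=\mathcal R_v(a\pm i\kappa)\big(1\pm i(y-\kappa)\mathcal R_v(a\pm iy)\big),$$
and the last factor has norm at most $2+\kappa/y$. Hence
$$Z\mathcal R_v(a\pm iy)\in\mathcal O_2\big(C(2+\kappa/y)\sqrt{r/\varepsilon},\ 3N_1+N_2\big).$$

*Step 3: conclusion.* Inserting this in (3.3), we find
$$\mathcal R_{v_{M'}}(z)-\mathcal R_{v_M}(z)\in\mathcal O_1\big(C(2+\kappa/y)^2r/\varepsilon,\ 6N_1+2N_2\big).$$
This difference has operator norm at most $2/y$. By (1.10) and (3.7),
$$|\Pi v_{M'}^\varepsilon(t,z)-\Pi v_M^\varepsilon(t,z)|\le(1+y^{-2})\Big[Cm^2\big(\omega(M)+\eta^2\omega(m)\big)+C\omega(m)+C_\eta\omega(M)\Big].$$
Let $M'\to\infty$ with $\varepsilon$ fixed. By Lemma A.1, $v_{M'}\to u_0$ in $X$. By Theorem 1.3, we may then replace $v^\varepsilon_{M'}$ by $u^\varepsilon$.

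Define $d_M$ as the infimum of the square bracket over $1\le m\le M$ and $0<\eta\le1$. For any fixed $m$ and $\eta$,
$$\limsup_{M\to\infty}d_M\le C(m^2\eta^2+1)\,\omega(m).$$
Taking $\eta=1/m$ and letting $m\to\infty$ gives $d_M\to0$. ∎

*Proof of Theorem 1.7.* Lemma A.1 shows that $u_0\in X_r$.

We first examine (1.8). For a real function $v$, let $\rho_v(x)=\int|k(s,v(x-2ts))|\,ds$. Fubini's theorem and the inequality $|E|^2\le4\int_E|s|\,ds$, valid for measurable $E\subset\mathbb R$, give
$$\|\rho_v\|_{L^1}=\|v\|_{L^1},\qquad\|\rho_v\|_{L^2}^2\le2\|v\|_{L^2}^2 .$$
Since $k(s,u_0)=k(s,v_M)+k(s,u_0-v_M)$, it follows that $ZD[v_M](t)\in L^2$ and
$$\|ZD[u_0](t)-ZD[v_M](t)\|_{L^1}\le\int_{|u_0|>M}|u_0|\,dx\to0. \tag{3.10}$$
For $v=u_0$ or $v=v_M$, Fubini's theorem also gives
$$\frac1{2i\pi}\int\frac{ZD[v](t,x)}{x-z}dx=\frac1{2i\pi}\int_{\mathbb R}\int_0^{v(y)}\frac{ds\,dy}{y+2ts-z}=\frac1{4i\pi t}\int\operatorname{Log}\Big(1+\frac{2tv(y)}{y-z}\Big)dy. \tag{3.11}$$
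The principal branch appears because a quotient of two points of the lower half-plane never lies in $(-\infty,0]$.

By Theorem 1.6 and (3.11), $v_M^\varepsilon(t)\rightharpoonup ZD[v_M](t)$ in $L^2$ for each $M$. Together with Lemma 3.2, (3.10) and (3.11), this proves (1.6) for $u_0$.

It remains to pass to the real line. Let $\varphi\in\mathcal S(\mathbb R)$ be real, put $w=u^\varepsilon(t)-v_M^\varepsilon(t)\in X_r$, and define
$$g(y)=\int\Pi w(x+iy)\varphi(x)\,dx.$$
Then $2\operatorname{Re}g(0^+)=\langle w,\varphi\rangle$. By the Cauchy–Riemann equations and Lemma 3.2,
$$|g^{(j)}(y)|\le2d_M\,y^{-2}\|\varphi^{(j)}\|_{L^1},\qquad0<y\le1.$$
Taylor's formula gives $g(0^+)=g(1)-g'(1)+\frac12g''(1)-\frac12\int_0^1y^2g'''(y)\,dy$. Therefore
$$\sup_{0<\varepsilon\le1}\big|\langle u^\varepsilon(t)-v_M^\varepsilon(t),\varphi\rangle\big|\le4d_M\sum_{j=0}^3\|\varphi^{(j)}\|_{L^1}.$$
Letting $\varepsilon\to0$ and then $M\to\infty$, and using (3.10), we obtain $u^\varepsilon(t)\to ZD[u_0](t)$ in $\mathcal S'$. If $u_0\in L^2_r$, then $\|u^\varepsilon(t)\|_{L^2}=\|u_0\|_{L^2}$, so the convergence holds weakly in $L^2$. ∎

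## 4 Final comments and open problems

1. As in [KLV1], solutions below $L^2$ are defined by continuous extension of the smooth flow. We do not give a meaning to $u^2$ for general $u\in C(\mathbb R,X_r)$, and we make no claim of unconditional uniqueness.

2. Formula (1.8) makes sense for all $u_0\in L^1_r$. However, Theorem 1.4 shows that the flow has no continuous extension to $L^1_r$, or to $L\log^\beta L$ with $\beta<1$. We do not know whether Theorem 1.7 holds for every $u_0\in X_r\cap L^1$.

3. In [G2, C], the limit is also written in terms of $(G+2tT_{u_0}-z)^{-1}$. Our proof does not use this operator, and we have not defined it under condition (1.7).

4. On the torus, the zero dispersion limit for bounded data is treated by Gassot [Ga] and Mæhlen [Mæ]. A periodic version of Lemma 1.9 would be a natural way to approach unbounded periodic data.

## A Appendix

The first lemma relates condition (1.7) to the space $X$.

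**Lemma A.1.** *If $u_0$ satisfies (1.7), then $u_0\in X$, and $u_0\mathbf 1_{|u_0|\le M}\to u_0$ in $X$ as $M\to\infty$.*

*Proof.* The function $u_0\mathbf 1_{|u_0|\le1}$ belongs to $L^2$. For $j\ge0$, let $q_j=u_0\mathbf 1_{2^j<|u_0|\le2^{j+1}}$ and $m_j=\|q_j\|_{L^1}$. Then $\sum(1+j)m_j<\infty$.

If $|q|\le|q_j|$, then $|\hat q|\le m_j$ and $\|q\|_{L^2}^2\le2^{j+1}m_j$. Using the first bound for $|\xi|\le4^{j+1}$ and the second elsewhere, we get
$$\|q\|_X\le C(1+j)m_j+C\big((1+j)2^{-j}m_j\big)^{1/2}.$$
The right-hand side is summable in $j$. Taking $q=q_j$ shows that $u_0\in X$. Taking $q=q_j\mathbf 1_{|u_0|>M}$, which vanishes when $2^{j+1}\le M$, gives the convergence. ∎

The second lemma is a critical Cwikel–Lieb–Rozenblum bound, of a type going back to Solomyak [So]. We prove it by Rumin's method [R], as used by Frank [F].

**Lemma A.2.** *Let $0\le V\in L^1\cap L^\infty$ and $b,\kappa>0$. Then*
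$$V^{1/2}(\kappa+b|D|)^{-1/2}\in\mathcal O_\infty\Big(1,\ \frac8{\pi b}\int V\log^+\frac{8V}\kappa\,dx\Big).$$

*Proof.* Let $H=\kappa+b|D|$. It suffices to bound the dimension of the spectral subspace of $H^{-1/2}VH^{-1/2}$ for $(1,\infty)$. Take orthonormal $g_1,\dots,g_N$ in this subspace, and set $h_j=H^{-1/2}g_j$ and $\rho=\sum|h_j|^2$. Then $N\le\int V\rho$.

By Bessel's inequality, for $E>0$,
$$\sum_j|(\mathbf 1_{H\le E}h_j)(x)|^2\le\frac1{2\pi}\int_{\kappa+b|\xi|\le E}\frac{d\xi}{\kappa+b|\xi|}=\frac1{\pi b}\log^+\frac E\kappa .$$
If $E\le\kappa e^{\pi b\rho(x)/4}$, this is at most $\rho(x)/4$. The triangle inequality in $\mathbb C^N$ then gives $\sum_j|(\mathbf 1_{H>E}h_j)(x)|^2\ge\rho(x)/4$. Hence
$$N=\sum_j\langle Hh_j,h_j\rangle=\int_{\mathbb R}\int_0^\infty\sum_j|\mathbf 1_{H>E}h_j|^2\,dE\,dx\ge\frac\kappa4\int\rho\,e^{\pi b\rho/4}dx .$$
Separating the cases $8V\le\kappa e^{\pi b\rho/4}$ and $8V>\kappa e^{\pi b\rho/4}$, we see that
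$$V\rho\le\frac\kappa8\rho\,e^{\pi b\rho/4}+\frac4{\pi b}V\log^+\frac{8V}\kappa .$$
Integration gives $N\le\frac N2+\frac4{\pi b}\int V\log^+(8V/\kappa)$, which is the claim. ∎
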